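# Room for a Second Walk: Disjoint Couplings and the Cutting Time of a Cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every transient graph, the edges left uncrossed by random interlacements at a level $u<\log 2$ contain, in a suitable coupling, a second random interlacement. On every finite graph, two walks whose length is a small multiple of the number of edges can be coupled so that, with high probability, they cross no common edge. No assumption is made on degrees or geometry. We deduce that for every finite connected graph $G$, the continuous-time walk cuts the cylinder $G\times\mathbb Z$ in time $|G|^{2+o(1)}$, with a lower bound of exact order $|G|^2$. A version of the coupling for sites shows that two simple random walks on $\mathbb Z^3$ can be coupled so that their ranges are disjoint with positive probability.

## 0. Introduction

This note concerns the part of a graph that a random walk leaves untouched. Dembo and Sznitman [5, 6] asked how long a walk needs to disconnect the cylinder $(\mathbb Z/N\mathbb Z)^d\times\mathbb Z$. Their lower bound in [6] comes from a route from top to bottom that the walk has spared, assembled from straight segments and planar pieces as in [2]. We show that on every graph such a route can be found, and that it can be taken to be *another random walk*.

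We first fix the setting. Graphs are simple, connected and locally finite. On a transient graph, let $P_x$ be the law of simple random walk from $x$. For a finite set $U$, put
$$e_U(x)=1_U(x)\deg(x)\,P_x[\text{no return to }U],\qquad \mathrm{cap}(U)=\sum_x e_U(x).\tag{0.1}$$
Random interlacements at level $u$ [17, 18] form a Poisson process of doubly infinite trajectories. Those that meet $U$, seen from their first visit to $U$, have intensity $u\sum_xe_U(x)P_x$. With this normalization each edge is crossed $2u$ times on average. Our main result is the following.

**Theorem 0.1.**

(i) *On any transient graph, if $u,v>0$ satisfy*
$$\sqrt u+\sqrt v\le\sqrt{\log 2},\tag{0.2}$$
*then random interlacements at levels $u$ and $v$ can be coupled so that almost surely no edge is crossed by both.*

(ii) *On any finite graph with $M\ge1$ edges, two stationary simple random walks of $t\ge1$ steps can be coupled so that they cross no common edge with probability at least $1-2e^{-M/(8t)}$.*

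In particular, on every transient graph, for $u<\log2$ and finite $U$,
$$\mathbb P\big[U\text{ is not joined to infinity by edges uncrossed at level }u\big]\le \exp\big\{-(\sqrt{\log 2}-\sqrt u)^2\,\mathrm{cap}(U)\big\}.\tag{0.3}$$
For $u=v$, the range of levels in (0.2) is optimal up to a factor 2, see Remark 2.1.

Percolation of the vacant set at small levels has been established on $\mathbb Z^d$ and on classes of graphs with some regularity, see for instance [3, 7, 17, 18]. The uncrossed edges are studied in [4] under the name of vacant net. We are not aware of an earlier result, even on $\mathbb Z^3$, placing one interlacement among the edges spared by another.

We now turn to cylinders. Let $G$ be a finite graph with $n\ge2$ vertices. Consider the continuous-time walk on $G\times\mathbb Z$ that jumps along each edge at rate 1, with vertical component $Z$. Its *cutting time* $S_G$ is the first time at which every path joining the two ends of the cylinder contains an edge that the walk has crossed. For an integer $h\ge1$, let $\tau_h=\inf\{t:|Z_t-Z_0|=h\}$.

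**Theorem 0.2.** *The following holds for every $G$, with absolute constants.*

(i) *Two walks, each started uniformly on $G\times\{0\}$ and stopped at its time $\tau_h$, can be coupled so that they cross no common edge with probability at least $1-2e^{-n/(6h)}$.*

(ii) *For every starting point $x$ and all $\gamma,\lambda>0$,*
$$P_x[S_G\le\tau_h]\le35\,e^{-n/(12h)},\tag{0.4}$$
$$P_x[S_G\le\gamma n^2]\le c\,\gamma^{1/3},\qquad P_x[S_G>\lambda n^2(\log n)^4]\le2e^{-c'\lambda}.\tag{0.5}$$

For tori and removal of sites, the limit law of the disconnection time is now known [8, 11, 16]. For general bases of bounded degree, Benjamini conjectured the order $|G|^{2+o(1)}$. Sznitman [15] proved the upper bound, and the lower bound under additional assumptions on $G$. He also observed that in discrete time the statement fails for unbounded degrees. Theorem 0.2 shows that for edges, and in continuous time, it holds for all graphs.

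Our last result concerns sites. Two independent walks on $\mathbb Z^3$ or $\mathbb Z^4$ almost surely intersect infinitely often [10]. Benjamini and Kozma [1] constructed a coupling on $\mathbb Z^4$ under which the ranges are disjoint with positive probability. To our knowledge the three-dimensional case was open.

**Theorem 0.3.**

(i) *For distinct $x,y\in\mathbb Z^3$, simple random walks $X,Y$ started at $x,y$ can be coupled so that*
$$\mathbb P\big[X_{[0,\infty)}\cap Y_{[0,\infty)}=\emptyset\big]\tag{0.6}$$
*is positive, and at least $1-c|x-y|^{-1/25}$.*

(ii) *Consider a graph with degrees at most $\Delta$. If it is transient, interlacements at any levels $u,v$ can be coupled so that each site is visited by both with probability at most $c(\Delta)\exp\{-c'(\Delta)/(u+v)\}$. If it has $n\ge2$ vertices, two stationary walks of $t\ge1$ steps can be coupled to have disjoint ranges with probability at least*
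$$1-2\exp\{-c'(\Delta)\,n/(t\log n)\}-c(\Delta)/n.$$

Here is the idea of the proofs. By Lupu's isomorphism [13], a Poisson cloud of paths can be placed inside the set where a free field $\varphi$ on the cable system exceeds $-f_1$. The function $f_1\ge0$ measures the intensity of the cloud. We place a second cloud in the set where the *same* vertex values satisfy $\varphi<f_2$. The two sets overlap, so this alone gives nothing.

However, given the vertex values, each cloud is dominated by an independent bond percolation. An edge can be open for both only when the field is small at its endpoints, and in that case the two opening probabilities sum to at most 1. We can therefore make the two events exclusive, one edge at a time. For sites, a similar argument works wherever the gradient of $\varphi$ is not too large.

That the discrete field has a margin over the cable field is the key to the work of Drewitz, Prévost and Rodriguez [7], who exploit it by renormalization. The point here is that this margin yields an exact coupling.

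Section 1 introduces clouds and proves the basic coupling, Theorem 1.3. Section 2 derives the three theorems from it.

Throughout, $c$ and $c'$ are positive absolute constants that may change from line to line. The constant $c_0$ is fixed, and dependence on a parameter is indicated, as in $c(\Delta)$.

## 1. Preparation

A *network* is a graph with vertex set $V$, conductances $a_{xy}=a_{yx}>0$ on its edges, and killing rates $\kappa_x\ge0$. Put $a_x=\kappa_x+\sum_{y\sim x}a_{xy}$. The associated walk steps from $x$ to $y$ with probability $a_{xy}/a_x$, and is killed with probability $\kappa_x/a_x$. For a path $w=(w_0,\dots,w_k)$ with $k\ge0$, set
$$m(w)=\frac{\prod_{i<k}a_{w_iw_{i+1}}}{\prod_{i\le k}a_{w_i}},\qquad g(x,y)=\sum_{w:\,x\to y}m(w).\tag{1.1}$$
We assume that the network is transient, that is, $g<\infty$.

For a finitely supported $\mu\ge0$, the potential $f=g\mu$ satisfies
$$a_xf(x)-\sum_{y\sim x}a_{xy}f(y)=\mu(x).\tag{1.2}$$
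If $V$ is finite, then $g\kappa=1$.

The *cloud* of $\mu$ is the Poisson process $W$ of finite paths with intensity
$$\tfrac12\,\mu(w_0)\,m(w)\,\mu(w_k).\tag{1.3}$$
We write $\mathcal E(W)$ for the set of edges crossed by its paths, and $\mathcal V(W)$ for the set of endpoints of these edges.

The *free field* $\varphi$ is the centered Gaussian field with covariance $g$. For neighbors $x,y$, the variance of $\varphi_x-\varphi_y$ is an effective resistance, so it is at most $1/a_{xy}$.

The next statement is a form of Lupu's isomorphism.

**Proposition 1.1.** *Let $V$ be finite, $\mu\ge0$ and $f=g\mu$. The cloud $W$ of $\mu$, the free field $\varphi$ and a random set of edges $\omega$ can be coupled so that $\mathcal E(W)\subseteq\omega$ and, given $\varphi$, the edges $xy$ belong to $\omega$ independently, with probabilities*
$$1-\exp\big\{-2a_{xy}\,(f(x)+\varphi_x)_+\,(f(y)+\varphi_y)_+\big\}.\tag{1.4}$$

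*Proof.* For $\mu=\kappa$, so that $f=1$, this is the known statement [13, 14, 19]. We recall how it arises.

Join each $x$ to an extra vertex $\partial$ with conductance $\kappa_x$. The cloud of $\kappa$ consists of the excursions from $\partial$ of the continuous-time walk, run until its local time at $\partial$ equals $1/2$. Replace the edges by cables, and the walk by Brownian motion on them. By the generalized second Ray–Knight theorem [9], the local time field $\ell$ can be coupled with the cable free field $\tilde\varphi$, which vanishes at $\partial$, so that $\ell\le\frac12(1+\tilde\varphi)^2$.

The crossed cables are connected to $\partial$, and $\ell>0$ on them. By continuity, $1+\tilde\varphi>0$ on them. Let $\omega$ be the set of edges on whose cable $1+\tilde\varphi$ is everywhere positive. Given the vertex values, the fields on the cables are independent Brownian bridges of durations $1/a_{xy}$. The reflection principle gives (1.4).

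A Doob transform reduces the general case to this one. We may assume $\mu\neq0$, so that $f>0$. Define a second network by
$$a'_{xy}=a_{xy}f(x)f(y),\qquad \kappa'_x=\mu(x)f(x).$$
By (1.2), $a'_x=a_xf(x)^2$, and hence $m'(w)=m(w)/(f(w_0)f(w_k))$. It follows that the cloud of $\kappa'$ in the new network is the cloud of $\mu$ in the old one, and that the new free field is $\varphi/f$. Finally,
$$a'_{xy}\Big(1+\frac{\varphi_x}{f(x)}\Big)_+\Big(1+\frac{\varphi_y}{f(y)}\Big)_+=a_{xy}\,(f(x)+\varphi_x)_+(f(y)+\varphi_y)_+ .\qquad\square$$

The constant $\log2$ comes from the following inequality.

**Lemma 1.2.** *If $A,B\ge0$ and $A+B\le2\sqrt{\log2}$, then $e^{-A^2}+e^{-B^2}\ge1$.*

*Proof.* By monotonicity we may take $A=(1+s)\sqrt{\log2}$ and $B=(1-s)\sqrt{\log2}$, with $0\le s\le1$. Then
$$e^{-A^2}+e^{-B^2}=2^{-s^2}\cosh(2s\log2).$$
The function $t\mapsto\log\cosh(2\sqrt t\log2)$ is concave, because $\tanh(z)/z$ decreases on $(0,\infty)$. It vanishes at $0$, and equals $\log(17/8)\geq\log 2$ at $1$. It is therefore at least $t\log2$ on $[0,1]$. Take $t=s^2$. $\square$

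We can now prove the result on which the rest of the note depends.

**Theorem 1.3.** *On a transient network, let $\mu_1,\mu_2\ge0$ be finitely supported, with clouds $W_1,W_2$. Put $b=g(\mu_1+\mu_2)$.*

(i) *If $a_{xy}\,b(x)b(y)\le2\log2$ for every edge $xy$, the clouds can be coupled so that $\mathcal E(W_1)\cap\mathcal E(W_2)=\emptyset$ almost surely.*

(ii) *If all conductances equal 1 and $a_x\le\Delta$ for all $x$, the clouds can be coupled so that, for every $x$,*
$$\mathbb P[x\in\mathcal V(W_1)\cap\mathcal V(W_2)]\le c(\Delta)\exp\{-c'(\Delta)/b(x)^2\}.\tag{1.5}$$

*Proof.* Assume first that $V$ is finite. Let $f_i=g\mu_i$, and use a single free field to define
$$\psi^1=f_1+\varphi,\qquad\psi^2=f_2-\varphi,\qquad\text{so that}\quad\psi^1+\psi^2=b.\tag{1.6}$$
For an edge $e=xy$, put
$$p^i_e=1-\exp\{-2a_{xy}(\psi^i_x)_+(\psi^i_y)_+\}.$$
Given $\varphi$, we will construct edge sets $\omega^1,\omega^2$, where $\omega^i$ has the product law with parameters $p^i_e$. Since $-\varphi$ is also a free field, Proposition 1.1 provides a conditional law for $W_1$ given $(\varphi,\omega^1)$, and one for $W_2$ given $(-\varphi,\omega^2)$. Sampling from these laws gives clouds with the correct distributions, and $\mathcal E(W_i)\subseteq\omega^i$. So it suffices to prove (i) and (ii) for $\omega^1,\omega^2$.

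*Edges.* We claim that for each edge $e=xy$,
$$p^1_e+p^2_e\le1.\tag{1.7}$$
If one of $\psi^1_x,\psi^1_y,\psi^2_x,\psi^2_y$ is non-positive, then one of the two terms vanishes. Otherwise, (1.6) and the Cauchy–Schwarz inequality give
$$\sqrt{2a_{xy}\psi^1_x\psi^1_y}+\sqrt{2a_{xy}\psi^2_x\psi^2_y}\le\sqrt{2a_{xy}b(x)b(y)}\le2\sqrt{\log2},$$
and Lemma 1.2 yields (1.7).

Now take independent uniform variables $U_e$ on $[0,1]$. The sets
$$\omega^1=\{e:U_e<p^1_e\},\qquad\omega^2=\{e:U_e>1-p^2_e\}$$
have the required laws, and they are disjoint. This proves (i).

*Sites.* We split each edge variable in two, a standard device in domination arguments, cf. [12]. Given $\varphi$, and for fixed $i$, let $\eta^i_{x,e}$ be independent Bernoulli variables with parameters $\sqrt{p^i_e}$, indexed by the pairs $x\in e$. Declare $e=xy$ to be in $\omega^i$ when $\eta^i_{x,e}=\eta^i_{y,e}=1$.

Let $A^i_x$ be the event that $\eta^i_{x,e}=1$ for some $e\ni x$. Independently at each vertex $x$, we couple the two vectors $(\eta^1_{x,e})_e$ and $(\eta^2_{x,e})_e$. We make $A^1_x$ and $A^2_x$ disjoint whenever
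$$\mathbb P[A^1_x\mid\varphi]+\mathbb P[A^2_x\mid\varphi]\le1,\tag{1.8}$$
and we take the two vectors independent otherwise. Then $x$ can be incident to both $\omega^1$ and $\omega^2$ only if (1.8) fails.

Suppose that (1.8) fails. Then $\psi^1_x$ and $\psi^2_x$ are both positive, so $\psi^1_x$, $\psi^2_x$ and $|\varphi_x|$ are all at most $b(x)$. By (1.2), $b(y)\le\Delta b(x)$ for $y\sim x$. Writing $D_x=\max_{y\sim x}|\varphi_y-\varphi_x|$, we get
$$p^i_{xy}\le2\psi^i_x(\psi^i_y)_+\le2b(x)\big((\Delta+1)b(x)+D_x\big).$$
The left side of (1.8) is at most $\sum_i\sum_{y\sim x}\sqrt{p^i_{xy}}$. The failure of (1.8) therefore implies
$$8\Delta^2\,b(x)\big((\Delta+1)b(x)+D_x\big)>1.$$
If $16\Delta^2(\Delta+1)b(x)^2\le1$, this forces $D_x>(16\Delta^2b(x))^{-1}$. Each increment of $\varphi$ along an edge has variance at most 1, so this event has probability at most
$$2\Delta\exp\{-(512\,\Delta^4b(x)^2)^{-1}\}.$$
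For larger values of $b(x)$, (1.5) holds once $c(\Delta)$ is chosen large. This proves (ii).

*Infinite networks.* Exhaust $V$ by finite connected sets $V_j$ containing the supports of $\mu_1$ and $\mu_2$, and kill the walk when it leaves $V_j$. The resulting clouds consist of the paths of $W_i$ that stay in $V_j$, and the potentials are at most $b$.

Apply the finite case, and take a subsequential weak limit of the laws of the two sets of crossed edges, in the compact product topology. The limit couples $\mathcal E(W_1)$ and $\mathcal E(W_2)$. The event that a given edge, or a given site, belongs to both depends on finitely many edges. The conclusions therefore pass to the limit. Finally, sample each cloud conditionally on its set of crossed edges. $\square$

## 2. Denouement

It remains to recognize the walks of the Introduction inside clouds with small potential. All conductances now equal 1.

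We will use the following observation several times. Suppose that a cloud yields a Poisson number, with mean $\alpha$, of independent samples from a law $Q$. Choose one of them uniformly, or draw a fresh sample if there is none. The result has law $Q$, and it comes from the cloud with probability $1-e^{-\alpha}$.

### Proof of Theorems 0.1 and 0.3 (ii)

Consider a transient graph and a finite set $U$. Keep the part of each interlacement trajectory between its first and last visits to $U$. By (0.1) and the last exit decomposition, these paths have intensity
$$u\,e_U(w_0)\,m(w)\,e_U(w_k).$$
They thus form the cloud of $\sqrt{2u}\,e_U$. Among the edges with both ends in $U$, they cross exactly those that the interlacement crosses.

Since $ge_U$ is the probability of visiting $U$, the clouds for the levels $u$ and $v$ satisfy
$$b\le\sqrt{2u}+\sqrt{2v}.$$
Under (0.2) we have $b^2\le2\log2$, and Theorem 1.3 (i) applies. Let $U$ increase to the whole graph, and take a limit as at the end of the proof of Theorem 1.3. This gives Theorem 0.1 (i). Since $b^2\le4(u+v)$, the same argument with Theorem 1.3 (ii) gives the first claim of Theorem 0.3 (ii).

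Now consider a finite graph with $n$ vertices and $M$ edges. Take $\kappa_x=\deg(x)/t$ and $\mu_1=\mu_2=\sqrt{2u}\,\kappa$, so that $b=2\sqrt{2u}$. Each cloud consists of a Poisson number, with mean $2uM/t$, of stationary simple random walks. These are killed at each step with probability $1/(t+1)$, independently of their positions. The number of them that make at least $t$ steps is Poisson, with mean at least $2uM/(et)$.

For $u=\frac14\log2$, this mean exceeds $M/(8t)$ and Theorem 1.3 (i) applies. This proves Theorem 0.1 (ii).

If the degrees are at most $\Delta$, then $a_x\le2\Delta$. Choose $u$ to be a small multiple of $1/\log n$, depending on $\Delta$, so that the right side of (1.5) is at most $c(\Delta)n^{-2}$. Summing over $x$, and using $2M\ge n$, proves the second claim of Theorem 0.3 (ii). $\square$

### Proof of Theorem 0.2

Put $u=\frac14\log2$. For $H\ge2$, let $\Lambda=G\times\{-H+1,\dots,H-1\}$, and kill the walk when it leaves $\Lambda$. Thus $\kappa=1$ on the two extreme levels of $\Lambda$, and $\kappa=0$ elsewhere. By Theorem 1.3 (i), two clouds $W_1,W_2$ of $\sqrt{2u}\,\kappa$ can be coupled so as to cross no common edge. Each has intensity $u\nu$, where
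$$\nu(w)=\kappa(w_0)\,m(w)\,\kappa(w_k).$$

For $K\subseteq\Lambda$ and $x\in K$, let $e^\Lambda_K(x)$ be $a_x$ times the probability that the walk from $x$ is killed before returning to $K$. Reversing the initial part of a path shows that
$$\begin{array}{c}\text{under }\nu,\text{ the paths that meet }K,\text{ seen from their first visit to }K,\\ \text{are killed walks started according to the measure }e^\Lambda_K.\end{array}\tag{2.1}$$
The total mass of $e^\Lambda_K$ is the effective conductance between $K$ and $\Lambda^c$.

For (i), take $H=h+1$ and $K=G\times\{0\}$. Then $e^\Lambda_K=2/H$ on $K$. So each cloud yields a Poisson number, with mean $2un/H\ge n/(6h)$, of walks started uniformly on $K$ and run beyond time $\tau_h$. This proves (i).

We turn to (0.4), which is trivial unless $h\le n$. Take $H=2h$. A walk started on one extreme level of $\Lambda$ leaves through the opposite side with probability $1/(2H)$. The paths joining the two extreme levels therefore have total $\nu$-mass $n/H$.

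Let $\mathcal D$ be the set of paths in $\Lambda$ whose edges cut the cylinder. If $W_2$ contains a path joining the extreme levels, then $W_1$ contains no path of $\mathcal D$. Consequently
$$1-e^{-u\nu(\mathcal D)}\le e^{-un/(2h)}.\tag{2.2}$$

Fix $y\in G$. Put $p=P_{(y,0)}[S_G\le\tau_h]$ and $K=\{y\}\times\{0,\dots,h-1\}$. A walk from $K$ stays in $\Lambda$ up to time $\tau_h$. By (2.1) and vertical translation invariance, $\nu(\mathcal D)$ is at least $p$ times the effective conductance between $K$ and $\Lambda^c$.

To bound this conductance, choose a subtree of $G$ with $h$ vertices containing $y$. At each of the levels $0,\dots,h-1$, send mass $h^{-2}$ from $y$ to each vertex of the subtree, and then vertically up to level $2h$. This unit flow uses at most $3h^2$ edges, each carrying at most $1/h$. By Thomson's principle the conductance is at least $1/3$.

Thus $\nu(\mathcal D)\ge p/3$, and (2.2) gives $up/6\le e^{-un/(2h)}$. Since $6/u<35$ and $u/2>1/12$, this proves (0.4).

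For the first bound in (0.5), take $h=\lceil\gamma^{1/3}n\rceil$. Kolmogorov's inequality gives
$$P_x[S_G\le\gamma n^2]\le2\gamma n^2/h^2+P_x[S_G<\tau_h].$$
The first term is at most $2\gamma^{1/3}$. The second vanishes if $h=1$, since no vertical edge is crossed before $\tau_1$. If $h\geq 2$, then $h\le2\gamma^{1/3}n$, and by (0.4) the second term is at most $c\gamma^{1/3}$.

The second bound in (0.5) follows the proof of Theorem 1.2 in [15]. We give the details, because the degrees are now unrestricted.

The horizontal component of the walk is independent of $Z$. Let $p_t$ be its symmetric heat kernel, and $\mathcal Q$ its Dirichlet form. For $F=p_t(y,\cdot)$, the spectral theorem gives $\mathcal Q(F)\le F(y)/t$. For $k\le n$, a connected set of $k$ vertices containing $y$ has a vertex at which $F\le1/k$. Hence $F(y)\le1/k+\sqrt{kF(y)/t}$, and so $F(y)\le2/k+k/t$. Taking $k=n\wedge\lceil\sqrt t\,\rceil$, we obtain
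$$p_t(y,y)\le c\,(n^{-1}+t^{-1/2}).\tag{2.3}$$
A function $F$ of mean zero satisfies $\max F^2\le n\mathcal Q(F)$, so the spectral gap is at least $n^{-2}$. Together with (2.3) at time $n^2$, this shows that $p_t(y',y)\ge1/(2n)$ for all $y,y'$ and all $t\ge c_0n^2$.

Call a *trial* a stretch of the walk of duration $2c_0n^2$ that starts on level 0. During a trial, the expected number of jumps from $(y,0)$ to $(y,1)$ is at least $c$. Given that there is such a jump, (2.3) bounds their expected number by
$$2+c\int_1^{2c_0n^2}(n^{-1}+t^{-1/2})\,t^{-1/2}\,dt\le c'\log n.$$
So each trial crosses this edge with probability at least $c/\log n$, whatever its starting point. With probability at least $3/4$, some number $J\le c(\log n)^2$ of trials crosses all $n$ edges between levels 0 and 1, and so cuts the cylinder.

Between trials we wait for $Z$ to return to 0. The total distance $\Sigma$ to be covered has mean at most $cJn$. Given $\Sigma$, the total waiting time is distributed as the hitting time of $\Sigma$ by $Z$ started at 0. It therefore exceeds $t$ with probability at most $cJn/\sqrt t$.

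It follows that $P_x[S_G>c\,n^2(\log n)^4]\le1/2$ for all $x$. The Markov property completes the proof of (0.5). $\square$

### Proof of Theorem 0.3 (i)

The bound (1.5) is summable over $\mathbb Z^3$ if the potential decays polynomially. We obtain such a potential by cutting each walk into longer and longer pieces, and placing sources only at their endpoints. We use the standard estimates $g(z,z')\asymp(1+|z-z'|)^{-1}$ and $P_0[X_j=z]\le cj^{-3/2}$, see [10].

Assume first that $D=|x-y|$ is large, and that $x=0$. Put $r_k=2^kD$ for $k\ge0$.

*Skeletons.* Cut a walk from $x_0=x$ into successive pieces. The length $\xi_k$ of the $k$-th piece is an independent geometric variable on $\{1,2,\dots\}$ with mean $r_k^2$. Let $x_k$ be the endpoint of this piece, and $q_k$ the law of $x_k-x_{k-1}$.

Given $x_{k-1}$, the piece equals a given path $w$ with probability at most $6r_k^{-2}m(w)$. Given the whole skeleton $(x_k)_{k\geq 0}$, the pieces are independent, with laws $Q_k$ satisfying
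$$Q_k(w)\le\frac{6\,r_k^{-2}\,m(w)}{q_k(x_k-x_{k-1})}.\tag{2.4}$$

Call the skeleton *regular* if, for all $k\ge1$,
$$|x_k-x_{k-1}|\le r_k^{1.02}\quad\text{and}\quad q_k(x_k-x_{k-1})\ge r_k^{-3.1}.$$
The increment $x_k-x_{k-1}$ has second moment $r_k^2$, and a ball of radius $r_k^{1.02}$ has at most $cr_k^{3.06}$ points. The skeleton therefore fails to be regular with probability at most
$$c\sum_kr_k^{-0.04}\le c'D^{-0.04}.$$
Let $(y_k)$ be an independent skeleton for the walk from $y$.

*The coupling.* Fix $K\geq 1$, and condition on both skeletons. If one of them is not regular, sample all the pieces independently. Otherwise put
$$\mu_1=\sum_{k=0}^Kr_k^{0.6}\,\delta_{x_k},\qquad\mu_2=\sum_{k=0}^Kr_k^{0.6}\,\delta_{y_k},$$
and couple their clouds by Theorem 1.3 (ii).

By (2.4), $Q_k\le6r_k^{1.1}m$. Hence by (1.3), the intensity of $W_1$ dominates
$$\sum_{k=1}^K\tfrac1{24}\,r_k^{0.1}\,Q_k.$$
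By thinning, $W_1$ contains independent Poisson processes with these $K$ intensities. We choose the first $K$ pieces of $X$ from them, as explained at the start of this section. We choose those of $Y$ from $W_2$ in the same way, and sample all later pieces independently. All $2K$ pieces come from the clouds, except with probability at most $2\sum_k\exp\{-r_k^{0.1}/24\}$.

Given both skeletons, each walk has its correct conditional law given its own skeleton. Thus $X$ and $Y$ are simple random walks, and *each is independent of the skeleton of the other*.

*Sites near the skeletons.* By this independence, $Y$ visits the ball of radius $r_k^{0.8}$ around $x_k$ with probability at most
$$c\,r_k^{0.8}\,\mathbb E\big[(1+|x_k-y|)^{-1}\big]\le c'\,r_k^{-0.2}.\tag{2.5}$$
For $k=0$ the last inequality holds because $|x_0-y|=r_0$. For $k\ge1$, condition on $x_{k-1}$ and $\xi_k$ and use the heat kernel bound. This shows that the expectation is at most $c\,\mathbb E[\xi_k^{-1/2}]\le c'/r_k$.

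The same estimate holds with the two walks exchanged. Except with probability $cD^{-0.2}$, they therefore have no common site in any of the balls of radius $r_k^{0.8}$ around $x_k$ or $y_k$, $k\ge0$.

*The other sites.* Let $z$ lie outside all these balls, and suppose that both skeletons are regular. Then $|x_k|,|y_k|\le cr_k^{1.02}$, and
$$b(z)\le c\sum_{k=0}^Kr_k^{0.6}\big(|z-x_k|^{-1}+|z-y_k|^{-1}\big).$$
If $r_k^2\le|z|$, both distances are at least $|z|/2$, since $D$ is large. Such terms occur only when $|z|\ge D^2$, and their sum is at most $c|z|^{-0.7}$. Every other term is at most $cr_k^{-0.2}$. Hence
$$b(z)\le c\,(D+|z|)^{-0.1}.\tag{2.6}$$
By (1.5), the probability that some such $z$ belongs to $\mathcal V(W_1)\cap\mathcal V(W_2)$ is at most
$$c\sum_{z\in\mathbb Z^3}\exp\{-c'(D+|z|)^{0.2}\}.$$

*Conclusion.* Every piece has at least one step, so the sites of a piece taken from $W_i$ belong to $\mathcal V(W_i)$. Adding the errors above, we find that
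$$\mathbb P\big[X_{[0,K]}\cap Y_{[0,K]}\ne\emptyset\big]\le cD^{-1/25},$$
with $c$ independent of $K$. Take a subsequential weak limit of these couplings as $K\to\infty$. For each $j$, the event $\{X_{[0,j]}\cap Y_{[0,j]}\ne\emptyset\}$ depends on finitely many steps, so its probability obeys the same bound in the limit. Letting $j\to\infty$ proves the quantitative claim. It also proves positivity when $D$ is large.

Finally let $x\ne y$ be arbitrary. We may assume that the first coordinate of $x$ is smaller than that of $y$. With probability $6^{-L}$, let both walks begin with $L$ straight steps, $X$ in direction $-e_1$ and $Y$ in direction $e_1$. On this event, continue with the coupling just constructed. On its complement, sample the two walks independently from their conditional laws.

The two initial segments are disjoint. From the tip of one segment, the expected number of visits to the other is at most $c$. From a point of that other segment, it is at least $c'\log L$. So each continuation hits the other walk's segment with probability at most $c/\log L$. For large $L$, the probability (0.6) is therefore at least $6^{-L}/2$. $\square$

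**Remark 2.1.**

1) On $\mathbb Z^d$, the probability that a given edge is crossed at level $u$ tends to $1-e^{-2u}$ as $d\to\infty$. A statement valid for all graphs therefore cannot allow $u=v>\frac12\log2$, while (0.2) allows $u=v=\frac14\log2$. The order $M$ in Theorem 0.1 (ii) is also optimal: on a large complete graph, a walk of $M$ steps crosses more than half of the edges.

2) For sites our result is weaker than for edges. Condition (1.8) can fail where the gradient of $\varphi$ is of order $1/b$. This causes the logarithm in Theorem 0.3 (ii), and it is why Theorem 0.2 does not contain the bound of [6] for the removal of sites. We do not know whether two interlacements on $\mathbb Z^3$, at small positive levels, can be coupled so as to have no common site at all. $\square$
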